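\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Po}{{\cal P}}
\newcommand{\M}{{\cal M}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{O_{\prec}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oW}{\overline{W}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Limit Theory of Growing Interfaces at Large Deposition Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study off-lattice ballistic deposition of discs on a line, when the
time $\tau$ and the length $n$ of the observed interface tend to infinity
together. Let $w=w(\tau)$ be the width of the infinite interface. The
thermodynamic limit holds for $n\ge w^{2+\eps}$. It fails for
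$\tau^\eps\le n\le w^{2-\eps}$, where the observed width is
$n^{1/2+o(1)}$. In the first regime the mean height has Gaussian
fluctuations, with limiting variance $w^{4+o(1)}$ and an explicit rate of
convergence. We also show that $w\ge\tau^{1/4-o(1)}$.
\end{abstract}

\section{Introduction}

Films grown by the random arrival of sticky particles become rough, and
the dependence of their roughness on time and sample size is a central
topic in statistical physics (Barab\'asi and Stanley \cite{BS}). A basic
model is off-lattice ballistic deposition (BD), which goes back to Vold
\cite{Vo}. This paper treats its planar version.

Let $\Po$ be a unit rate Poisson process on $\R\times(0,\infty)$. For each
$(y,s)\in\Po$, a disc of radius one falls vertically at time $s$ with its
center above $y$. It stops on first touching the horizontal substrate or
an earlier disc. Let $H_\tau(x)$ be the height of the top of the deposit
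above $x$ at time $\tau$, and put
$$
D(\tau):=EH_\tau(0),\qquad w(\tau):=(\Var H_\tau(0))^{1/2}.
$$
The {\em mean height} and {\em surface width} over $[0,n]$ are given by
$$
\oH(n,\tau):=\frac1n\int_0^nH_\tau(x)\,dx,\qquad
\oW^2(n,\tau):=\frac1n\int_0^n\big(H_\tau(x)-\oH(n,\tau)\big)^2dx .
$$
As in Penrose \cite{Pe}, these are averages over the substrate rather
than over exposed particles.

The scaling theory of Family and Vicsek \cite{FV} predicts that
\begin{equation}\label{FV}
\oW(n,\tau)\approx\min(n^\alpha,\tau^\beta),
\end{equation}
and Kardar, Parisi and Zhang \cite{KPZ} (KPZ) predict the roughness
exponent $\alpha=1/2$ and the growth exponent $\beta=1/3$.

Much less has been proved. For fixed $\tau$, Penrose and Yukich \cite{PY}
obtained thermodynamic limits and central limit theorems as $n\to\infty$.
B{\l}aszczyszyn, Yogeshwaran and Yukich \cite{BYY} allow dependent
arrivals, still at a fixed time. Two questions left open in \cite{PY} are
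what happens when $n$ and $\tau$ grow together, and how the limiting
variance depends on $\tau$. Penrose \cite{Pe} showed that
$c\log\tau\le w^2(\tau)=o(\tau^2)$. For lattice BD, Sudijono \cite{Su}
recently bounded the variance by $C\tau$, and Chatterjee \cite{Ch} has the
bound $C\tau/\log\tau$ for a synchronous Gaussian variant.

This paper locates, up to factors $\tau^{o(1)}$, the length at which the
thermodynamic limit sets in. Above this length we prove a central limit
theorem for the mean height and relate its variance to $w$. Below it we
obtain (\ref{FV}) with $\alpha=1/2$. We do not determine $\beta$.

The proofs combine an integration by parts formula, which comes from
translation invariance, with a bound on the cliffs that overhangs create.
The first idea is due to Gu and Quastel \cite{GQ} for the KPZ equation;
see also Gu, Quastel and Xian \cite{GQX} on covariance and coalescence.
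The way we play height fluctuations against path fluctuations follows
Bal\'azs and Sepp\"al\"ainen \cite{BaS}. To control cliffs we show that
the growth speed is not a piecewise affine function of the slope. Stronger
regularity has recently been obtained for lattice first and last passage
percolation \cite{OA,JRS}, and variance bounds of order $n^{2/3}$ for some
planar first passage models have been proposed in drafts discussed in
\cite{Dr}. Those results do not cover BD.

\section{Statement of Results}

Write $w=w(\tau)$, $\oH=\oH(n,\tau)$ and $\oW=\oW(n,\tau)$. The notation
$o(1)$ refers to $\tau\to\infty$.

\subsection{Thermodynamic limits}

\begin{theo}\label{LLN}
(a) $\tau^{1/4-o(1)}\le w(\tau)\le\tau^{1/2+o(1)}$.

(b) For each $\eps>0$ there is a constant $C$ such that for all
$\tau\ge C$ and $n\ge w^2$,
$$
\left\|\frac{\oH-D(\tau)}{w}\right\|_2+
\left\|\frac{\oW^2}{w^2}-1\right\|_2\le Cn^\eps\frac{w}{\sqrt n}.
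$$

(c) Fix $\eps>0$. If $\tau\to\infty$ and $1\le n\le w^{2-\eps}$, then
$\Var(\oH)/w^2\to1$ and $\oW/w\to0$ in $L^2$.

(d) Fix $\eps>0$. If $\tau\to\infty$ and $n\ge\tau^\eps$, then
$$
\frac{\log\oW-\log\min(n^{1/2},w)}{\log\tau}\longrightarrow0
\quad\mbox{in probability.}
$$
\end{theo}

{\em Remarks}

(i) By (b) and (c), the sample mean and variance of the heights estimate
$D(\tau)$ and $w^2$ consistently, on the scale of the fluctuations, when
$n\ge w^{2+\eps}$. They do not when $n\le w^{2-\eps}$.

(ii) Part (d) is (\ref{FV}) at the level of exponents, with $\alpha=1/2$
and with $w(\tau)$ in place of $\tau^\beta$. Part (a) replaces the
logarithmic lower bound of \cite{Pe} by a power law.

\subsection{Gaussian fluctuations}

Let $\Phi$ be the standard normal distribution function, and let
$$
\sigma_\tau^2:=\lim_{n\to\infty}n\Var\,\oH(n,\tau)
=\int_\R\Cov(H_\tau(0),H_\tau(x))\,dx .
$$

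\begin{theo}\label{CLT}
(a) $\sigma_\tau^2=w(\tau)^{4+o(1)}$.

(b) For each $\eps>0$ there is a constant $C$ such that for all
$\tau\ge C$ and $n\ge w^2$,
$$
\sup_{z\in\R}\left|P\left[\frac{\sqrt n\,(\oH-D(\tau))}{\sigma_\tau}\le z
\right]-\Phi(z)\right|\le Cn^\eps\frac{w}{\sqrt n}.
$$
\end{theo}

{\em Remarks}

(i) It was suggested in \cite{PY} that the limiting variance might reveal
the scaling exponents. By (a), the growth exponent exists and equals
$\beta$ if and only if $\sigma_\tau^2=\tau^{4\beta+o(1)}$. The KPZ value
would give $\sigma_\tau^2=\tau^{4/3+o(1)}$ and the threshold
$n=\tau^{2/3+o(1)}$.

(ii) The theorems concern a window in the infinite deposit. If $n$ is an
integer and discs fall only on $[0,n]$, then the left sides in Theorems
\ref{LLN}(b) and \ref{CLT}(b) still tend to zero when $\tau\to\infty$ and
$n\ge w^{4+\eps}$. This is shown at the end of Section 3.

(iii) We do not extend the central limit theorem of \cite{PY} for the
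width functional. Nor do we treat higher dimensions or surface relaxation.

\section{Methods}

Let $T$ be a large parameter. All times and lengths are bounded by a fixed
power of $T$. A quantity is {\em negligible} if it is $O(T^{-p})$ for
every $p$. An event holds {\em with overwhelming probability} (w.o.p.) if
its complement has negligible probability. We write $X\prec Y$, or
$X=\Op(Y)$, if for each $\eps>0$ we have $|X|\le T^\eps Y$ w.o.p.
Estimates are uniform in their parameters, so polynomially many may be
imposed at once. The variables involved have moments of all orders bounded
by powers of $T$, by the chain counts below. Exceptional events therefore
contribute negligibly to expectations.

We use the Harris inequality and the Mecke formula (Theorems 20.4 and 4.4
of \cite{LP}). The former says that increasing functions of $\Po$ are
positively correlated. The latter says that the expected sum of
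$g(p_1,\dots,p_j,\Po)$ over distinct points of $\Po$ equals
$\int Eg(p_1,\dots,p_j,\Po\cup\{p_1,\dots,p_j\})\,dp_1\cdots dp_j$.

\subsection{Chains of discs}

Let $k(u):=\sqrt{1-u^2}$ for $|u|\le1$ and $K(u):=\sqrt{4-u^2}$ for
$|u|\le2$, both being $-\infty$ elsewhere. A {\em chain} from $(a,s)$ to
$(x,t)$ is a sequence of discs with centers $y_1,\dots,y_j$, arriving in
this order during $(s,t]$, whose {\em weight}
$$
k(y_1-a)+\sum_{i<j}K(y_{i+1}-y_i)+k(x-y_j)
$$
is finite. The empty chain has weight zero and requires $a=x$. The
{\em trajectory} of a chain equals $a$ before its first disc,
$(y_i+y_{i+1})/2$ between consecutive discs, and $x$ after its last disc.
Since $K(u)=2k(u/2)=\max_z\{k(z)+k(u-z)\}$, a chain can be cut along its
trajectory, and chains can be joined, without loss of weight.

Let $L(a,s;x,t)$ be the largest weight, written $L(a,x)$ when the times
are clear. As in \cite{Pe}, an initial profile $f$ evolves into
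$F(x)=\sup_a\{f(a)+L(a,x)\}$. We call a maximizing $a$ a {\em root} of
$x$. For $a<a'$ and $x<x'$ we have
\begin{equation}\label{monge}
L(a,x)+L(a',x')\ge L(a,x')+L(a',x).
\end{equation}
Indeed, for a single disc the right side is finite only if the disc covers
all four points, and then equality holds. The inequality is preserved
under the composition $\sup_z\{L_1(a,z)+L_2(z,x)\}$: apply it to $L_1$ or
to $L_2$, according to the order of the two intermediate points.

Let $f,\hat f$ evolve into $F,\hat F$, and let $x\le x'$. Suppose that an
$f$-root of $x'$ is at most an $\hat f$-root of $x$. Then (\ref{monge})
gives
\begin{equation}\label{cross}
F(x')-F(x)\le\hat F(x')-\hat F(x).
\end{equation}
The same holds whenever $\hat f-f$ is nondecreasing, since for the other
order of the roots it follows by exchanging $f$ and $\hat f$.

For the tilted profile $f(a)=\theta a$ we speak of $\theta$-roots. These
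are nondecreasing in $\theta$. Put
$$
h_t^\theta(x):=\sup_a\{\theta(a-x)+L(a,0;x,t)\},\qquad
e_t(\theta):=Eh^\theta_t(0).
$$
Then $h^\theta_t$ is stationary in $x$, $h^0_t=H_t$, and $e_t$ is even and
convex. Let $m_t$ be the right derivative of $e_t$. Tilts always lie in a
bounded set.

\begin{lemm}\label{basic}
(a) Simultaneously, all chains of duration $t$ have $\Op(1+t)$ discs.

(b) For $\eps>0$, w.o.p.\ $L(a,s;x,t)\ge0$ whenever
$t-s\ge2|x-a|+T^\eps$.

(c) The function $t\mapsto e_t(\theta)$ is superadditive, and
$v(\theta):=\lim_t e_t(\theta)/t$ is finite and at least
$\max(\pi,|\theta|/3)$. For each $\theta$, simultaneously for all $x$, $t$
and all starting times,
$$
h^\theta_t(x)=v(\theta)t+\Op(1+\sqrt t).
$$
\end{lemm}

\pf The expected number of sequences of $j$ discs forming a chain of
duration $t$ from a unit interval is at most $(4t)^j/j!$. This gives (a).
For (b), wait successively for a center in each unit interval from $a$ to
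$x$. The waiting times are independent standard exponentials.

The concentration argument in (c) adapts that of Aldous \cite{Al} and
Sudijono \cite{Su}. For a profile $f$ which is finite only on a set of
polynomial diameter, let
$\Psi_r(f):=E\sup_{a,x}\{f(a)+L(a,0;x,r)+\theta x\}$. This increases in
$f$ and $r$, and $\Psi_{r+1}(f)-\Psi_r(f)\prec1$ by (a) applied to the
last unit of time. Put $f_j:=L(0,0;\cdot,j)$ and $\Lambda:=T^\eps$. Then
$\Psi_{t-j}(f_j)$ is a martingale, and by time reversal its final value
has the law of $h^\theta_t(0)$. By (a), w.o.p.
$$
f_j(x)\le f_{j+1}(x)\le\Lambda+\sup_{|a-x|\le\Lambda}f_j(a).
$$
By (b), fresh deposition for time $3\Lambda$ raises $f_j$ above the last
supremum w.o.p. So w.o.p.
$\Psi_r(f_j)\le\Psi_r(f_{j+1})\le\Psi_{r+3\Lambda}(f_j)+\Lambda+1$. Thus
the martingale increments are $\Op(1)$, and Burkholder's inequality gives
$h^\theta_t(0)-e_t(\theta)\prec1+\sqrt t$. Monotonicity in the time
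interval and (b) extend this from integer to real parameters.

To get $e_{s+t}\ge e_s+e_t$, pass through a root for the later time
interval, which is independent of the earlier one. Concentration gives
$e_{2t}-2e_t\le C_\eps t^{1/2+\eps}$. Summing over dyadic times shows that
$0\le vt-e_t\le C_\eps t^{1/2+\eps}$ for $t\ge1$. Each disc covering a
point raises it by at least the chord, so $v\ge\int_{-1}^12k=\pi$. Finally
$v(\theta)\ge|\theta|/3$ by (b). \qed

\subsection{Absence of high cliffs}

A single disc can raise the interface by the full height of an overhang,
so we need a bound on such heights. It rests on the following fact.

\begin{lemm}\label{poly}
The derivative $v'$ takes infinitely many values.
\end{lemm}

\pf Suppose not. As $v$ is even, convex and unbounded, it has a corner
$\theta_0$ between affine pieces with slopes $u_1<u_2$. Take $T=t$. Define
the {\em score} of a chain with duration $t$ and displacement $z$ as its
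weight plus $\theta_0z-v(\theta_0)t$. Scores are additive. The best score
from a given point has mean $e_t(\theta_0)-v(\theta_0)t\le0$.

Let $u\in\{u_1,u_2\}$. The {\em deviation} of a trajectory $z(\cdot)$ is
$d:=\sup_r|z(r)-z(0)-ur|$. The {\em lane} of width $\ell$ is
$\{(z,r):|z-ur|\le\ell,\ 0\le r\le t\}$. Choose $\theta'$ and $\rho>0$
with $v'=u$ on $[\theta'-\rho,\theta'+\rho]$. Apply Lemma \ref{basic}(c)
with $\theta'\pm\rho$ up to the time of greatest deviation, and with
$\theta'$ afterwards. This shows that all chains of duration $t$ satisfy
\begin{equation}\label{dev}
\mbox{score}+(\theta'-\theta_0)(z-ut)\le\Op(\sqrt t)-\rho d .
\end{equation}
Call the chain from the origin that maximizes the left side the
{\em leading chain}. The maximum is $\Op(\sqrt t)$, so the deviation and
score of the leading chain are $\Op(\sqrt t)$.

Consider the following two statements.
\begin{itemize}
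\item[$({\rm C}_c)$] There is an open interval $U$ such that,
simultaneously for $a\in[0,1]$ and $(x-a)/t\in U$, some chain from $(a,0)$
to $(x,t)$ has score at least $-\Op(t^c)$.
\item[$({\rm L}_c)$] For both $u$, each $\eps>0$ and all large $t$, with
probability at least $t^{-\eps}$ the lane of width $t^{1/2+\eps}$ contains
a chain of duration $t$ with score at least $-t^{c+\eps}$.
\end{itemize}
Lemma \ref{basic}(b) gives $({\rm C}_1)$, and the leading chain gives
$({\rm L}_{1/2})$.

{\em Step 1: $({\rm C}_c)$ and $({\rm L}_{c'})$ imply $({\rm C}_{c'})$ if
$c\le2c'$.} Let $u_0$ be the midpoint of $U$, let $s:=t^{1/2+4\eps}$, and
let $x/t$ lie in a compact subset of $(u_1,u_2)$. Write $t=3s+t_1+t_2$ and
$\lfloor x\rfloor=3su_0+u_1t_1+u_2t_2$. This describes a route of three
short legs separated by two long legs, with $t_1,t_2$ of order $t$. Along
each long leg put $\lceil t^{2\eps}\rceil$ lanes as in $({\rm L}_{c'})$,
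side by side with gaps of length $3$. They are independent, so w.o.p.\ one
of them contains a chain as in $({\rm L}_{c'})$. Their total width is
$o(s)$, so $({\rm C}_c)$ supplies the three connections at cost
$\Op(s^c)$.

{\em Step 2.} Let $p(\ell,x)$ be the probability that the lane of width
$\ell$ contains a chain of duration $t$ with score above $x$. If
$({\rm C}_c)$ holds with $c\in\{1/2,1/3\}$, then
\begin{equation}\label{lane}
p(\ell,x)\prec\ell x^{-1/c},\qquad 1\le\ell,x\le t^2 .
\end{equation}
We may assume $p:=p(\ell,x)\ge t^{-6}$. Put $\lceil t^\eps/p\rceil$
independent lanes side by side, starting at time $s:=Ct^\eps\ell/p$ inside
the interval $sU$. W.o.p.\ one contains such a chain, and then the best
score from the origin at time $s+t$ is at least $x-\Op(s^c)$. Its mean is
nonpositive, so $x\prec s^c$. This gives (\ref{lane}).

{\em Step 3: $({\rm C}_c)$ implies $({\rm L}_{c'})$ for
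$(c,c')=(1/2,1/3)$ and $(1/3,1/6)$.} Put $y:=t^{c'}$ and
$\lambda:=y/\sqrt t$. Let $X$ be the maximum of $\mbox{score}-\lambda d$
over chains of duration $t$ starting in $[0,\sqrt t]$. For $y\le x\le t$,
summing (\ref{lane}) over the pairs $(2^{j+1}x/\lambda,2^{j-1}x)$,
$j\ge0$, gives $P[X>x]\prec x^{1-1/c}/\lambda$. Also $X^+\prec\sqrt t$. In
both cases it follows that
\begin{equation}\label{Xtail}
P[X>x]\prec(y/x)^2,\qquad y\le x\le t.
\end{equation}

Let $J:=\lceil t\rceil$, and cut the leading chain of duration $Jt$ into
$J$ blocks, with scores $S_i$ and deviations $d_i$. Then
$\sum S_i\prec J$, and $\sum d_i\prec J\sqrt t$ by (\ref{dev}). So the
integers $b_i:=\lfloor(z(it)-uit)/\sqrt t\rfloor$ have total variation at
most $Jt^\eps$ w.o.p.

Suppose that events $B_{i,b}$ depend only on the period $(it,(i+1)t]$ and
have probability at most $p$. Then
\begin{equation}\label{greedy}
\#\{i:B_{i,b_i}\mbox{ occurs}\}\prec1+J\sqrt p .
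\end{equation}
This is the usual count for greedy paths (cf.\ \cite{Ma}). The expected
number of $j$-tuples of occurring events, with distinct $i$ and with total
variation in $b$ at most $Jt^\eps$, is at most
$\binom Jj2^j\binom{\lceil Jt^\eps\rceil+j}{j}p^j\le(CJ^2t^\eps p/j^2)^j$.

Now $S_i-\lambda d_i$ is bounded by the translate of $X$ indexed by
$(i,b_i)$. Using (\ref{Xtail}) and (\ref{greedy}) at dyadic levels, we get
$\sum S_i^+\prec Jy$, and hence $\sum|S_i|\prec Jy$. So w.o.p.\ at least
half of the blocks have $S_i\ge-t^\eps y$ and $d_i\le t^{1/2+\eps}/2$. One
more use of (\ref{greedy}) gives $({\rm L}_{c'})$.

{\em Step 4.} Steps 1 and 3 yield in turn $({\rm C}_{1/2})$,
$({\rm L}_{1/3})$, $({\rm C}_{1/3})$ and $({\rm L}_{1/6})$. In
$({\rm L}_{1/6})$, compress time by the factor $1+\kappa$, where
$\kappa:=t^{-3/4-\eps}$ and $\eps$ is small. The intensity becomes
$1+\kappa$. The chain now has duration $t':=t/(1+\kappa)$ and lies in the
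lane of width $2t^{1/2+\eps}$. Its score rises by $v(\theta_0)(t-t')$, and
so exceeds $t^{1/4-2\eps}$.

On a region of area $V$, the likelihood ratio between the intensities
$1+\kappa$ and $1$ has second moment $e^{\kappa^2V}$, which is bounded
here. By Cauchy--Schwarz, such a chain exists at unit intensity with
probability at least $t^{-2\eps}/C$. But (\ref{lane}) with $c=1/3$ bounds
this probability by $t^{-1/4+8\eps}$, a contradiction. \qed

\begin{lemm}\label{cliff}
If $|\theta|\le1/\log T$, then $h^\theta_t(x')-h^\theta_t(x)\prec1$
simultaneously for all $t$ and all $x\le x'\le x+1$.
\end{lemm}

\pf Let $F^\theta_r$ be the profile at time $t$ grown from $a\mapsto\theta a$
at time $t-r$. Let $\theta'<\theta''$ be fixed points of differentiability
with $v'(\theta')<v'(\theta'')$, and let $\theta'-\theta$ be bounded below
by a positive constant. Fix $b>0$ and suppose that
$r':=T^{3b/4}\le r\le T^b$. We claim that w.o.p.
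\begin{equation}\label{casc}
F^\theta_r(x')-F^\theta_r(x)\le
F^{\theta''}_{r'}(x')-F^{\theta''}_{r'}(x).
\end{equation}
Let $a$ be the position at time $t-r'$ of an optimal chain for
$F_r^\theta(x')$, and let $a'$ be a root for $F^{\theta'}_{r'}(x')$. By
Lemma \ref{basic}(c), the first profile at time $t-r'$ is within
$\Op(\sqrt r)$ of an affine function of slope $\theta$. Adding the
inequalities that express the optimality of $a$ and $a'$ gives
$(\theta'-\theta)(a-a')\le\Op(\sqrt r)$. Lemma \ref{basic}(c) at nearby
tilts shows that w.o.p.\ $a'=x+(v'(\theta')+o(1))r'$, and likewise for the
roots of $F^{\theta''}_{r'}(x)$. These roots therefore exceed $a$, and
(\ref{cross}) gives (\ref{casc}).

By Lemma \ref{poly} there are arbitrarily long increasing sequences of
positive tilts along which $v'$ exists and strictly increases. Given
$\eps$, a fixed number of applications of (\ref{casc}) thus bounds the
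increment by that of a profile of age at most $T^\eps$. The latter is
$\Op(T^\eps)$ by Lemma \ref{basic}(a). Reflection gives the lower bound.
\qed

\subsection{An identity for add one costs}

Fix $t\ge1$, points $x_1<x_2$, and a concave initial profile $f$ with
Lipschitz constant at most $A:=T^{10}$. Let $F_i$ be the height at
$(x_i,t)$. Consider a disc $p=(y,s)$, whether or not it belongs to $\Po$.
Let $\eta(p)$ be the height at which its center lands. Let $\zeta_i(p)$ be
the largest weight of the part of a chain running from the center of $p$
to $(x_i,t)$, and put $\Gamma:=\zeta_2-\zeta_1$. The add one cost of $p$
for $F_i$ is
$$
\Delta_i(p)=(\eta(p)+\zeta_i(p)-F_i)^+ .
$$
The discs of the optimal chain for $F_i$ are a.s.\ unique, since the value
of a chain is strictly concave in each center. Let $\M$ be the event that
the two optimal chains share a disc. On $\M$ they agree up to their last
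common disc.

The heights are discontinuous in the centers, so we first smooth them. For
$N\ge A+2$, allow trajectories to move sideways at any time, at cost $N$
per unit length. This replaces $k$ and $K$ by their least $N$-Lipschitz
majorants. A concave function of $x-a$ satisfies (\ref{monge}). Hence
(\ref{monge}) persists, and $\Gamma(y,s)$ is nondecreasing in $y$.

A chain with $j$ discs that beats the empty chain has total horizontal
length at most $(A+3)(j+1)$. The expected number of such chains is at most
$(CAt/j)^j$. So only finitely many chains matter, uniformly in $N$, and
all moments are polynomial in $T$. This justifies the interchanges below.
The smoothed heights decrease to the true ones as $N\to\infty$.

Let $\phi$ be nondecreasing and $C^1$, with $\phi'$ of polynomial growth.
Write $\partial_p$ for the derivative in the center of $p$. In the
smoothed model,
\begin{equation}\label{ward}
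-E\Big[\phi(F_2-F_1)\sum_{p\in\Po}\partial_pF_2\Big]=J_N:=
E\int_0^t\!\!\int_\R\min(\Delta_1,\Delta_2)\,\phi'(\Gamma)\,
\partial_y\Gamma\,dy\,ds .
\end{equation}
Indeed, by the Mecke formula the expectation on the left is that of
$\iint\phi(F_2-F_1+\Delta_2-\Delta_1)\partial_y\Delta_2\,dy\,ds$. Write
$\Delta_2=(\Delta_2-\Delta_1)^++\min(\Delta_1,\Delta_2)$. The first term
contributes a total derivative. Integrate the second by parts, and note
that $F_2-F_1+\Delta_2-\Delta_1=\Gamma$ where both costs are positive.

The next lemma compares $J_N$ with the probability of $\M$.

\begin{lemm}\label{local}
Fix $\eps>0$ and put $\Lambda:=T^\eps$. Up to negligible additive errors,
the following hold with an absolute constant $C$.

(a) If $f(a)=\theta a$ with $|\theta|\le1/\log T$, then
$$
\limsup_NJ_N\le\Lambda^C
E\Big[1_\M\sup_{|b|\le2\Lambda}\phi'(F_2-F_1+b)\Big].
$$

(b) If $f(a)=-A|a-a_0|$ and $x_2-x_1>2$, then
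$$
\liminf_NJ_N\ge\Lambda^{-C}E[1_\M\,\phi'(F_2-F_1)].
$$
\end{lemm}

\pf W.o.p., each unit interval in the relevant region receives between $2$
and $2\Lambda$ centers in each period of length $\Lambda$. Then no link of
an optimal chain lasts longer than $\Lambda$, since a disc covering the
trajectory would improve the chain.

We shall need room to insert discs. Divide $[0,t]$ into equal {\em slots}
of length between $1/(2\Lambda)$ and $1/\Lambda$. Within a slot, form
clusters by joining centers at distance at most $8$. W.o.p.\ the relevant
clusters have at most $\Lambda$ discs. The centers, their slots and the
order within each cluster determine all chains; call these the {\em order
data}. Given the order data, the arrival times in a cluster are uniform
order statistics. Hence, with conditional probability at least $1/2$,
\begin{equation}\label{room}
\mbox{a specified cluster cuts its slot into pieces longer than }
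\Lambda^{-4}.
\end{equation}
Call a period {\em quiet at $y$} if it has length $\Lambda^{-4}$ and no
center arrives within distance $4$ of $y$ during it.

(a) Extend $\Gamma$ to the end points by $\Gamma(x_1):=-\infty$ and
$\Gamma(x_2):=\infty$. Call $(y,s)$ a {\em fork} if there are $q_1,q_2$
with $\Gamma(q_1)<\Gamma(q_2)$ such that, for $i=1,2$:
\begin{itemize}
\item $q_i$ is $x_i$, or a later disc whose slot is within $\Lambda$ of
the slot of $s$;
\item if $(y,s)$ is added, some chain to $x_i$ passing directly from
$(y,s)$ to $q_i$ has value at least $F_i$.
\end{itemize}
This definition refers to the true model.

Suppose the inner integral in (\ref{ward}) is nonzero for infinitely many
$N$. For each such $N$ there is $y_N$ where both costs are positive and
$\Gamma(y_N,s)$ differs from all the numbers $\Gamma(q)$, $q\in\Po$. If
$q_i$ is the best successor of $(y_N,s)$ towards $x_i$, then optimality
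gives $\Gamma(q_1)\le\Gamma(y_N,s)\le\Gamma(q_2)$, and so both
inequalities are strict. Pass to a subsequence with fixed chains and
$y_N\to y$. Almost surely, each $\zeta_i(q)$ is eventually constant in $N$
or tends to $-\infty$. Hence $(y,s)$ is a fork.

By Lemma \ref{cliff}, w.o.p.\ any add one cost is less than $\Lambda$, and
so is the cost of adding five nearby discs during a quiet period. Since
$\Gamma$ is monotone, the upper limit of the inner integral is at most
$2\Lambda^2\psi$, where $\psi:=\sup_{|b|\le\Lambda}\phi'(F_2-F_1+b)$. It
remains to bound the sum over slots of
$E[\psi;\mbox{the slot has a fork}]$. The existence of a fork, its center
and its rank in the neighboring cluster depend only on the order data. By
(\ref{room}), at the cost of a factor $2$ we may assume that the slot has
a fork $(y,s)$ inside a period that is quiet at $y$.

Choose intervals $I_-\subset[y-0.2,y-0.1]$ and $I_+\subset[y+0.1,y+0.2]$
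of length $\Lambda^{-2}$. Require that they contain no point at distance
$1$ from $x_1$ or $x_2$, or at distance $2$ from a center arriving within
time $2\Lambda$ of $s$. This excludes only $O(\Lambda)$ points. During the
quiet period, insert five discs in the order
$$
y_1\in I_-,\quad y_2\in I_+,\quad y_3\in[y-0.1,y+0.1],\quad
y_4\in I_-,\quad y_5\in I_+ .
$$
Call these a {\em stack}. The set of possible stacks has measure at least
$\Lambda^{-30}$. A stack has two properties.

First, in the chains that define the fork we may replace $y$ by
$y_j,y_3,y_l$. Here $j\in\{1,2\}$ is on the side of the predecessor and
$l\in\{4,5\}$ on the side of $q_i$. This adds at least $3$ to their
values. So both optimal chains use the stack.

Second, any optimal chain that meets the stack uses $y_3$, whether it
starts from $f$ or from an earlier disc. A chain leaving the stack at
$y_j$, $j\le2$, could instead go on through $y_3$ and $y_{j+3}$. By the
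choice of $I_\pm$ its next link survives and loses less than $1$, while
the new links gain more than $3$. A chain entering at $y_4$ or $y_5$ is
treated symmetrically, and a link that skips $y_3$ is improved by
including it. In particular $\M$ holds after the insertion, which changes
$F_2-F_1$ by at most $\Lambda$.

By the Mecke formula, it now suffices to show that w.o.p.\ at most
$\Lambda^C$ five-tuples $G\subset\Po$ can be obtained as stacks from
$\Po\setminus G$ in this way. Let $c_i(G)\in[3,\Lambda]$ be the decrease
in $F_i$ when $G$ is removed. Say that $G$ has type 1 if its fork has
$\Gamma(q_1)<F_2-F_1$, the heights being those of $\Po$. Otherwise
$\Gamma(q_2)>F_2-F_1$, and $G$ has type 2.

Let $G$ have type 1, and let $G'$ be a stack arriving more than $2\Lambda$
later. Along the optimal continuation from $q_1$ to $x_1$, the function
$\Gamma$ is nonincreasing. At the middle disc of $G'$ it equals $F_2-F_1$,
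because both optimal chains pass there. So the continuation avoids that
disc, and by the second property it avoids $G'$. By the first property,
$F_1(\Po\setminus G')\ge F_1(\Po\setminus G)+3$, that is,
$$
c_1(G')\le c_1(G)-3 .
$$
The same holds for type 2 and $c_2$. Hence all stacks lie in $O(\Lambda)$
periods of length $O(\Lambda)$. They lie next to the optimal chain, so
Lemma \ref{basic}(a) and the local bound on the number of centers give the
required count.

(b) On $\M$, let $p=(y,s)$ be the last common disc. Let $c(p)$ be the
smaller of the decreases in $F_1,F_2$ when $p$ is removed. Fatou's lemma
and the Mecke formula give
$$
\liminf_NJ_N\ge E[1_\M\,c(p)\,\partial_y\Gamma(p)\,\phi'(F_2-F_1)].
$$
Let the two trajectories leave $p$ at $y+d_1$ and $y+d_2$. Then
$\partial_y\Gamma(p)=k'(d_1)-k'(d_2)$. As $x_2-x_1>2$, at least one chain
has a further disc. By symmetry, suppose that the earliest such disc is on
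the second chain. Its center is $y+2d_2$, and it does not cover $y+d_1$,
since the first chain would otherwise use it. As $d_1\le d_2$, we get
$-1\le d_1\le2d_2-1$. On $[2d_2-1,d_2]$ we have
$-k''\ge(4(1-d_2))^{-3/2}$. Hence $\partial_y\Gamma(p)\ge1/8$.

It remains to arrange that $c(p)\ge1$ without changing $F_2-F_1$. By
(\ref{room}), at the cost of a factor $2$ we may assume that a quiet
period immediately precedes $p$. Given this and the two optimal chains,
the other discs form a Poisson process conditioned on a decreasing event.
By the Harris inequality, at the cost of a factor $e^2$ we may assume that
none of them arrives in $[s,s+\Lambda]$ at distance between $2$ and
$2+1/\Lambda$ from $y$.

Insert a disc $p'$ during the quiet period, within distance $1/\Lambda$ of
$y$. Put it on the side of the predecessor of $p$, or of $a_0$ if there is
none. Then $\eta(p')\ge\eta(p)-1/2$. In the absence of $p$ we also have
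$\zeta_i(p')\le\zeta_i(p)+1/2$. Indeed, the only relevant successors
available to $p'$ but not to $p$ are end points or discs of the two
chains. These are reached from $p'$ with weight $o(1)$, and from $p$ with
nonnegative weight.

The link from $p'$ to $p$ has weight above $1.9$. So the insertion raises
$F_1$ and $F_2$ equally, $p$ remains the last common disc, and now
$c(p)\ge1$. The inserted disc can be recovered as the predecessor of $p$,
and it ranges over a set of measure $\Lambda^{-5}$. The Mecke formula
completes the proof. \qed

\subsection{The correlation length}

In this subsection $1\le t\le T$. Lemma \ref{cliff} lets us pass from
integer to real points, so the estimates hold simultaneously in $x,x'$.

\begin{lemm}\label{upper}
(a) If $|\theta|\le1/\log T$, then
$h^\theta_t(x')-h^\theta_t(x)\prec(1+|x'-x|)^{1/2}$.

(b) Let $\xi\ge T^{-3}$ and $|\theta|+\xi\le1/\log T$. Suppose that $m_t$
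increases by at most $\xi^{-2}$ on $(\theta-\xi,\theta+\xi)$. Then
$h^\theta_t(x)-e_t(\theta)\prec\xi^{-1}$, and every $\theta$-root $a$ of
$x$ satisfies $a-x-m_t(\theta)\prec\xi^{-2}$.

(c) If $1/T\le\theta\le1/(2\log T)$, then every $2\theta$-root $a$ of $x$
satisfies $a-x\ge m_t(\theta)/2-\Op(\theta^{-2})$.
\end{lemm}

\pf Put $Y_x:=h^\theta_t(x)-h^\theta_t(0)$, and let $\M_x$ be the event
$\M$ for the points $0,x$. In the smoothed model, translation invariance
gives $\partial_xh^\theta_t(x)=-\sum_p\partial_ph^\theta_t(x)$. So
(\ref{ward}) with $\phi(b)=2j(b-\theta x)^{2j-1}$ computes
$\partial_xEY_x^{2j}$. Integrating and using Lemma \ref{local}(a), we get
\begin{equation}\label{mom}
EY_r^{2j}\prec1+\int_0^rE[1_{\M_x}(1+|Y_x|)^{2j-2}]\,dx .
\end{equation}
Induction on $j$ gives (a). It also gives $Y_r\prec\sqrt\ell$ for all $r$,
provided that $\ell\ge1$ and, for each $\eps$, $P[\M_x]$ is negligible for
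$x>T^\eps\ell$.

For (b), suppose that $h^{\theta'}_t-e_t(\theta')\prec B/\xi$ for
$|\theta'-\theta|\le\rho\xi$, where $B\ge1$ and $\rho\le1$ is a constant.
This holds with $B=T$ and $\rho=1$. If $|\theta'-\theta|\le\rho\xi/2$ and
$a$ is a $\theta'$-root of $x$, then
$$
h_t^{\theta'\pm\rho\xi/2}(x)\ge h_t^{\theta'}(x)\pm\rho\xi(a-x)/2 .
$$
Hence $a-x-m_t(\theta)\prec B\xi^{-2}$. On $\M_x$ the points $0$ and $x$
have a common root, so at tilt $\theta'$ we may take $\ell=B\xi^{-2}$
above. By Lemma \ref{basic}(a), the heights at $0$ and $T^2$ agree
w.o.p.\ with i.i.d.\ variables. Therefore
$h^{\theta'}_t-e_t(\theta')\prec\sqrt B/\xi$. We have replaced $(B,\rho)$
by $(\sqrt B,\rho/2)$, and finitely many steps make $B\le T^\eps$.

For (c), let $\theta_j:=\theta(1+j/J)$ and
$\mu_j:=T^\eps+\theta^2m_t(\theta_j)$, $0\le j\le J$. Since $m_t\le Ct$,
the $\mu_j$ lie in $[T^\eps,T^2]$. So if $J=J(\eps)$ is large, some $j<J$
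has $\mu_{j+1}\le\mu_j^{5/4}$. Cut $[\theta_j,\theta_{j+1}]$ into
$\lceil\mu_{j+1}^{1/3}\rceil$ equal pieces. One of them satisfies the
hypothesis of (b). The roots at its midpoint satisfy, w.o.p.,
$$
a-x\ge m_t(\theta_j)-\Op(\mu_j^{5/6}\theta^{-2})
\ge m_t(\theta_j)-\tfrac12\mu_j\theta^{-2}
\ge\tfrac12m_t(\theta)-T^\eps\theta^{-2}.
$$
Roots increase with the tilt, and (c) follows. \qed

Define the {\em correlation length} $R_t$ by
$$
\delta_t:=\sup\{\theta\ge0:\theta^2m_t(\theta)\le1\},\qquad
R_t:=1+\delta_t^{-2}.
$$
Then $m_t(\delta_t)\ge\delta_t^{-2}$. Also $R_t\le Ct$, since $m_t\le Ct$
on $[0,1]$.

\begin{lemm}\label{scale}
(a) $H_t(x)-e_t(0)\prec\sqrt{R_t}$.

(b) $R_s\prec R_t$ for $1\le s\le t$, and the optimal chain for $H_t(x)$
stays within distance $\Op(R_t)$ of $x$.

(c) $R_t\ge t^{1/2-o(1)}$ as $t\to\infty$.
\end{lemm}

\pf Put $\xi_t:=\frac12\min(\delta_t,1/\log T)$. Lemma \ref{upper}(b)
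applies with $\xi=\xi_t$ and $\theta\in\{0,\pm\xi_t\}$. This gives (a),
and shows that the $\pm\xi_t$-roots of $x$ lie within $\Op(R_t)$ of $x$.

Let $a$ be the position at time $t-s$ of the optimal chain for $H_t(x)$.
Let $b$ be a $\xi_s$-root of $x$ for the period $(t-s,t]$. Adding the two
optimality inequalities and using Lemma \ref{upper}(a), we get
$$
\xi_s(a-b)\le H_{t-s}(a)-H_{t-s}(b)\prec(1+|a-b|)^{1/2}.
$$
(For $t-s<1$ use Lemma \ref{basic}(a).) Together with the reflected bound,
this gives $a-x\prec R_s$. Hence
$H_{t-s}(a)-H_{t-s}(x)\prec\sqrt{R_s}$, and so
$$
e_t(0)\le e_{t-s}(0)+e_s(0)+\Op(\sqrt{R_s}).
$$
Suppose that $\theta:=T^\eps\delta_s\le1$; otherwise $R_s\le1+T^{2\eps}$.
We have $e_t(\theta)\ge e_{t-s}(0)+e_s(\theta)$, and therefore
$$
\theta m_t(\theta)\ge e_t(\theta)-e_t(0)
\ge(\theta-\delta_s)\delta_s^{-2}-\Op(\delta_s^{-1})>1/\theta .
$$
Thus $\delta_t\le T^\eps\delta_s$, which proves $R_s\prec R_t$. Applying
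$a-x\prec R_s$ at integer $s$, and Lemma \ref{basic}(a) in between,
completes (b).

For (c) we vary the intensity, in the spirit of Wehr and Aizenman
\cite{WA}. Take $T=t$, $\ell:=t^\eps R_t$ and $\kappa:=(\ell t)^{-1/2}$.
Let $H^\ell_t(x)$ be the height at $x$ when only discs with centers within
$\ell$ of $x$ fall. By (a) and (b), $H^\ell_t(0)-e_t(0)\prec\sqrt{R_t}$.
The variable $H^\ell_{(1+\kappa)t}(0)$ has the law of $H^\ell_t(0)$ at
intensity $1+\kappa$, and the likelihood ratio has second moment $e^2$. So
it obeys the same estimate. But its mean is larger by at least
$\pi\kappa t$. Hence $\sqrt{t/\ell}\prec\sqrt{R_t}$, which gives (c). \qed

The last lemma shows that the exponent $1/2$ in Lemma \ref{upper}(a) is
attained below the correlation length.

\begin{lemm}\label{lower}
Take $T=t$, fix a small $\gamma>0$, and let
$t^{3\gamma}\le r\le t^{-6\gamma}R_t$. Then
$$
\frac1r\int_0^rP\big[|H_t(x)-H_t(0)|\le t^{-\gamma}\sqrt r\,\big]\,dx
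\prec t^{-\gamma}.
$$
\end{lemm}

\pf We compare $H_t$ with growth from a seed, for which $\M$ is almost
certain. For $a,x\in[0,r]$ put
$$
F(a,x):=\sup_{a'}\{L(a',0;x,t)-A|a'-a|\},\qquad U(a,x):=F(a,x)-F(a,0).
$$
By Lemma \ref{basic}(a,b), w.o.p.\ the roots lie within $t^{-8}$ of $a$.
Except with probability $O(t^{-7})$, no disc has an edge that close to
$a$. Both optimal chains then start with the first disc covering $a$. So
$P[\M^c]=O(t^{-7})$ for the points $0,x$.

Let $\theta:=2t^\gamma\delta_t$. By Lemmas \ref{upper}(c) and
\ref{scale}(c), w.o.p.\ all $\theta$-roots of $x$ exceed $x+R_t/3$, and
all $(-\theta)$-roots are below $x-R_t/3$. Let $a\in[-1,r+1]$. By
(\ref{cross}), the increments on $[-1,r+1]$ of $L(a,\cdot)$, $F(a,\cdot)$
and $H_t$ lie between those of the profiles with tilts $\pm\theta$. This
has two consequences.

First, for $x\in[0,r]$ the difference $|U(a,x)-H_t(x)+H_t(0)|$ is bounded
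w.o.p.\ by a nonnegative variable of mean $2\theta x$. Second, by Lemma
\ref{upper}(a), the oscillation of $L(a,\cdot)$ on $[-1,r+1]$ is
$\Op(\sqrt r)$, since $\theta r\le\sqrt r$. By time reversal the same
holds in the variable $a$. So the oscillation $\omega$ of $F$ on $[0,r]^2$
has $E\omega\prec\sqrt r$.

Put $\kappa:=t^{-\gamma}\sqrt r$. Choose $\phi$ with $|\phi|\le1$ and
$\phi'\ge1/(3\kappa)$ on $[-2\kappa,2\kappa]$. In the smoothed model
$-\sum_p\partial_pF=\partial_aF+\partial_xF$, and
$$
\Big|\int_0^r\phi(U)\partial_xF\,dx\Big|\le\omega,\qquad
\Big|\int_0^r\phi(U)\partial_aF\,da\Big|\le3\omega .
$$
The first bound holds because $\partial_xF=\partial_xU$. The second
follows on integrating by parts, since $U$ is monotone in $a$ by
(\ref{monge}). The upper limit of the smoothed oscillations is at most the
true one. Integrate (\ref{ward}) over $[0,r]^2$ and apply Lemma
\ref{local}(b) for $x>2$. This gives
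$$
\frac1{r^2}\int_0^r\!\!\int_0^rP[|U(a,x)|\le2\kappa]\,da\,dx
\prec\frac{\kappa}{\sqrt r}+\frac1r\prec t^{-\gamma}.
$$
By Markov's inequality, replacing $\{|U|\le2\kappa\}$ by
$\{|H_t(x)-H_t(0)|\le\kappa\}$ adds at most
$O(\theta r/\kappa)=O(t^{-\gamma})$. \qed

\subsection{Proofs of the theorems}

Write $R:=R_\tau$ and first take $T=\tau$. Lemma \ref{scale}(a) gives
$w^2\prec R$. Lemma \ref{lower} with $r=\tau^{-6\gamma}R$ gives a point $x$
with $4w^2\ge E(H_\tau(x)-H_\tau(0))^2\ge\tau^{-8\gamma}R/2$. Thus
\begin{equation}\label{wR}
w^2=\tau^{o(1)}R .
\end{equation}
Since $\tau^{1/2-o(1)}\le R\le C\tau$, Theorem \ref{LLN}(a) follows.

Next let $n\ge w^2$. For large $\tau$ we have $\tau\le n^3$, and we take
$T=n^3$. Put $\ell:=n^\eps R$. By Lemma \ref{scale}(b), w.o.p.\ $H_\tau$
agrees on $[0,n]$ with the $2\ell$-dependent process $H^\ell_\tau$. Hence
Lemma \ref{scale}(a) gives, for $j=1,2$,
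$$
\Var\Big(\frac1n\int_0^n(H_\tau(x)-D(\tau))^j\,dx\Big)\prec R^{j+1}/n .
$$
Now $\oW^2=n^{-1}\int_0^n(H_\tau-D(\tau))^2dx-(\oH-D(\tau))^2$, and
$\oH-D(\tau)\prec\sqrt R$. With (\ref{wR}), this yields Theorem
\ref{LLN}(b).

We also have
\begin{equation}\label{pairs}
\oW^2(n,\tau)=\frac1{2n^2}\int_0^n\!\!\int_0^n
(H_\tau(x)-H_\tau(y))^2\,dx\,dy .
\end{equation}
So Lemma \ref{upper}(a) gives $E\oW^2\le\tau^{o(1)}n$ for $1\le n\le w^2$.
Since $E\oW^2+\Var\,\oH=w^2$, we obtain Theorem \ref{LLN}(c) and the upper
bound in (d).

For $n\ge\tau^\gamma w^2$, the lower bound in (d) follows from (b). For
smaller $n$, put $r:=\min(n,\tau^{-6\gamma}R)$. By Lemma \ref{lower}, with
probability tending to one, at least half of the pairs in $[0,r]^2$ have
heights differing by more than $\tau^{-\gamma}\sqrt r$. Then by
(\ref{pairs}),
$$
\oW^2(n,\tau)\ge\frac rn\,\oW^2(r,\tau)\ge\frac{\tau^{-2\gamma}r^2}{4n}
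\ge\tau^{-20\gamma}n .
$$
As $\gamma$ is arbitrary, this completes Theorem \ref{LLN}.

Finally we prove Theorem \ref{CLT}. Let
$g(x):=\Cov(H_\tau(0),H_\tau(x))$. By the Harris inequality,
$0\le g\le w^2$. By Lemma \ref{upper}(a), $g(x)\ge w^2/2$ for
$|x|\le\tau^{-\eps}w^2$ and large $\tau$. For $|x|\ge\tau^\eps R$, Lemma
\ref{scale}(b) with $T=\tau+|x|$ shows that $g(x)=O((\tau+|x|)^{-p})$ for
every $p$. Integrating and using (\ref{wR}) gives (a). For $n\ge w^2$ and
$T=n^3$, the same bounds give
$$
0\le\sigma_\tau^2-n\Var\,\oH=\int\min(|x|/n,1)\,g(x)\,dx\prec R^3/n .
$$
So we may replace $\sigma_\tau^2$ by $n\Var\,\oH$ in (b), with error
$\Op(R/n)$.

We may also assume $n\ge4\ell$, since the bound is otherwise trivial after
enlarging $\eps$. Cut $[0,n]$ into intervals of length between $2\ell$ and
$4\ell$, and let $X_i$ be the centered integrals of $H^\ell_\tau$ over
them. These are $1$-dependent. For such a sequence, the Kolmogorov
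distance of the standardized sum from $\Phi$ is at most
$C\sum E|X_i|^3/(\Var\sum X_i)^{3/2}$, with $C$ absolute (Theorem 2.6 of
Chen and Shao \cite{CS}). By Lemma \ref{scale}(a) and part (a), this is
$$
\Op\left(\frac{(n/\ell)\,\ell^3R^{3/2}}{(nR^2)^{3/2}}\right)
=\Op\big(n^{2\eps}\sqrt{R/n}\,\big).
$$
In view of (\ref{wR}), Theorem \ref{CLT}(b) follows.

It remains to justify Remark (ii) after Theorem \ref{CLT}. Suppose discs
fall only on $[0,n]$. By Lemma \ref{scale}(b), w.o.p.\ the heights at
distance at least $\ell$ from the ends are unchanged, both at time $\tau$
and at time $\tau-5\ell$. The remaining heights decrease, but only by
$\Op(\ell)$. If $\tau\le5\ell+1$ this follows from Lemma \ref{basic}(a).
Otherwise, use the chains of Lemma \ref{basic}(b) to reach them from an
interior point at time $\tau-5\ell$. Thus $\int_0^nH_\tau\,dx$ changes by
$\Op(R^2)$, and $\int_0^n(H_\tau-D(\tau))^2dx$ by $\Op(R^3)$. When
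$n\ge w^{4+\eps}$ these changes are $o(\sqrt n\,\sigma_\tau)$ and
$o(nw^2)$ respectively, as required.

\end{document}
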